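\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{teor}{Theorem}[section]
\newtheorem{defin}[teor]{Definition}
\newtheorem{lemm}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{osse}[teor]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\de}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}

\title{On the failure of the energy equality for the\\
three-dimensional defocusing wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
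 The equation $u_{tt}+\delta u_t-\Delta u+|u|^{p-1}u=0$, $\delta\ge0$,
 is considered for a real unknown in three space dimensions. For every
 sufficiently large $p$ it is shown to have nonzero weak solutions that
 are continuous in time with values in the energy space and have compact
 support in space and time. Hence weak solutions of finite energy need not
 satisfy the energy equality, and even the state of rest does not evolve
 uniquely. For $\delta=0$, every continuous nonnegative function of time
 is the energy of some solution. The proof is by convex integration. Its
 building block is a weakly nonlinear wave confined to a guide whose wall
 is produced by the nonlinearity itself.
\end{abstract}

\noindent{\bf Key words:}~~wave equation, supercritical nonlinearity,
weak solution, energy equality, convex integration.

\vspace{2mm}

\noindent{\bf AMS (MOS) subject classification:} 35L71, 35D30, 35A02, 35L05.

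\section{Introduction}
\label{sec:intro}

We consider the semilinear wave equation
\begin{equation}\label{eqn}
  u_{tt}+\delta u_t-\Delta u+\beta(u)-\lambda u=g,
  \qquad \beta(u)=|u|^{p-1}u,
\end{equation}
for a real function $u$ on $Q=(0,T)\times\Omega$. Here $\Omega\subset\RR^3$
is a smooth bounded domain, $\delta,\lambda\ge0$, and $u=0$ on
$\de\Omega$. Our construction is local, so the domain and the boundary
condition are not important. The case of main interest is $g=0$.

Equation \eqref{eqn} is the basic model of a self-interacting scalar field,
and of vibrations under a stiff restoring force. When $p$ is large, $\beta$
is nearly zero on compact subsets of $(-1,1)$ and very large outside
$[-1,1]$. It is then a soft form of the constraint $|u|\le1$ that occurs
in contact mechanics and in phase transitions. Regular solutions with
$\delta=0$, $g=0$ conserve the energy
\begin{equation}\label{defE}
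  \calE(u,u_t)=\int_\Omega\Big(\frac12|u_t|^2+\frac12|\nabla u|^2
   +\frac{|u|^{p+1}}{p+1}-\frac\lambda2u^2\Big)\dd x .
\end{equation}

Our starting point is the work of Bonetti, Rocca, Scala and Schimperna
\cite{BRSS}. They treat a genuine constraint $\beta$, with the strong damping
$-\delta\Delta u_t$ in place of $\delta u_t$. They construct solutions of
finite energy, prove an energy inequality, propose it as a test of physical
admissibility, and leave open the corresponding equality. Behind this lies an
older question: does a wave equation with a fast-growing monotone
nonlinearity force its finite energy solutions to obey the energy balance?

For power nonlinearities and strong damping the theory is complete, since
Kalantarov and Zelik \cite{KZ} proved well-posedness in the energy space for
every $p$. Without strong damping, global solutions satisfying an energy
inequality exist for every $p$, by work of Segal \cite{Se}, Lions \cite{Li}
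and Strauss \cite{Sa}. For $p<5$ the problem in the whole space is well posed
(see \cite{GV}, and \cite{MLS} for the damped equation). For $p=5$ this is true
in the Strichartz class \cite{SS,KSZ}. For $p>5$, the energy equality and the
uniqueness of these solutions have been standing questions since \cite{Se,Li}.
A solution satisfying the energy inequality agrees with a regular one as long as
the latter exists \cite{St,MM}. Not knowing whether all weak solutions obey the
energy estimate, one builds attractors from limits of Galerkin approximations
\cite{Ze}. Blow-up of real solutions in supercritical regimes has been studied
very recently in \cite{CIP,SWZ}, and convex integration has been brought to
semilinear wave equations by Qu and Zhang \cite{QZ}. To our knowledge, the
literature contains no finite energy solution of \eqref{eqn} that violates the
energy equality.

We show that both questions have a negative answer when $p$ is large.
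For $g=0$ we prove that:\\[2mm]
$(i)$~~there are solutions, continuous in the energy space, that start from
rest and return to rest, and they are dense in $L^2(Q)$;\\[1mm]
$(ii)$~~if $\delta=\lambda=0$, the energy can follow any prescribed continuous
nonnegative profile. In particular it can decrease strictly and reach zero in
finite time.\\[2mm]
The result has two limitations. The threshold for $p$ is a large absolute
constant, which we do not compute, so exponents just above $5$ are not covered.
Moreover, we do not claim that these solutions are limits of viscous or Galerkin
approximations.

Let us explain the method. As in the constructions of Scheffer \cite{Sc},
Shnirelman \cite{Sh} and De~Lellis and Sz\'ekelyhidi \cite{DS} for the Euler
equations, we remove the residual of an approximate solution in infinitely many
stages. As in \cite{BV,MS}, the corrections are highly concentrated. Ours are
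sparse periodic arrays, with the scaling of Cioranescu and Murat \cite{CM}.
Each element of the array is a time-periodic approximate solution that equals a
Coulomb potential $q/(4\pi|x|)$ outside a ball. The charges $q$ cancel the old
residual. The scheme converges if the residual of one element is much smaller
than $q$ in $L^1$.

The difficulty is to find such an element. A defocusing nonlinearity does not
confine oscillations, and confining them by an external force creates a residual
at least comparable to the charge. We use the following observation. Let a region
of unit size oscillate for a unit time according to $Y''+\beta(Y)=0$, with a large
velocity $m$. Up to powers of $p$, cutting off this oscillation creates a residual
of size $m$ in $L^1$. On the other hand, a small wave of much higher frequency
feels a potential $\beta'(Y)$ whose time integral has size $m^2$. Rare bursts of
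this kind therefore act as a reflecting wall at almost no cost. We make a long
cylindrical guide from such a wall and send three resonant modes along it. Their
sum has deeper troughs than crests, so the nonlinearity has a nonzero mean, and
this mean supplies the charge. All other harmonics are removed by correctors under
a small divisor condition, as in weakly nonlinear geometric optics \cite{JMR}.

Section~\ref{sec:main} contains the notation, two classical facts and the main
theorem. The proof occupies Section~\ref{sec:proofs}, which ends with some remarks.

\section{Preliminary notions and main result}
\label{sec:main}

We write $\Box=\de_t^2-\Delta$ and $\Gamma(x)=1/(4\pi|x|)$. The symbol $D$ denotes
the gradient in $(t,x)$, and $\|\cdot\|$ the norm of $L^2(\Omega)$. The energy
space is $(H^1_0(\Omega)\cap L^{p+1}(\Omega))\times L^2(\Omega)$, and we set
\[
  \calX:=C([0,T];H^1_0(\Omega)\cap L^{p+1}(\Omega))\cap C^1([0,T];L^2(\Omega)).
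\]
The scaling of the equation is described by
\begin{equation}\label{alpha}
  \alpha:=\frac2{p-1},\qquad \sigma:=1-2\alpha .
\end{equation}
If $\Box u+\beta(u)=0$, then $\rho^{-\alpha}u(t/\rho,x/\rho)$ solves the same
equation, and its energy is multiplied by $\rho^\sigma$.

We shall use two classical facts. The first concerns the Bessel function $J_0$.
It satisfies $-1/2<J_0\le1$ on $[0,\infty)$ and $|J_0|<1/2$ on $[2,\infty)$.
By McMahon's expansion \cite[\S15.53]{Wa}, its positive zeros $j_1<j_2<\dots$ obey
\begin{equation}\label{mcmahon}
  j_l^2=\frac{\pi^2}{16}(4l-1)^2+\frac14+O(l^{-2}).
\end{equation}
On radial functions in a disc of radius $\ell$, the Dirichlet Laplacian has the
simple eigenvalues $j_l^2/\ell^2$, with eigenfunctions $J_0(j_l|\cdot|/\ell)$.
The second fact is that the irrationality exponent of $\pi^2$ is less than $6$
\cite{RV}. Consequently there is $c>0$ such that
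\begin{equation}\label{irrat}
  |\pi^2I+I'|\ge c\,(I')^{-5}\qquad\text{for all integers $I$ and $I'\ge1$.}
\end{equation}

\begin{defin}\label{def:sol}
 An\/ {\rm energy solution} is a function $u$ such that
 \[
   u\in L^\infty(0,T;H^1_0(\Omega)\cap L^{p+1}(\Omega)),\qquad
   u_t\in L^\infty(0,T;L^2(\Omega)),
 \]
 and \eqref{eqn} holds in the sense of distributions on $Q$.
\end{defin}

\noindent
The pair $(u,u_t)$ is then weakly continuous in the energy space. Thus the initial
data and $\calE(t):=\calE(u(t),u_t(t))$ are well defined. The {\sl energy
inequality}\/ between the times $s<t$ is
\begin{equation}\label{enineq}
  \calE(t)+\delta\int_s^t\|u_t\|^2\le\calE(s)+\int_s^t\!\!\int_\Omega g\,u_t,
\end{equation}
and the {\sl energy equality}\/ is the same relation with an equal sign.

\begin{teor}\label{teo:main}
 There is an absolute constant $p_0$ such that the following statements hold
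 for every real $p\ge p_0$ and all $\Omega$ and $T$.
 \begin{itemize}
 \item[(a)] Let $\delta,\lambda\ge0$ and $g\in C^1(\overline Q)$. Let
  $v\in C^3(\overline Q)$ vanish on $[0,T]\times\de\Omega$ and satisfy
  \eqref{eqn} outside a compact subset of $Q$. Then for every $\eta>0$ there is
  an energy solution $u\in\calX$ such that $u-v$ has compact support in $Q$ and
  \[
    \max_{t\in[0,T]}\|u(t)-v(t)\|\le\eta .
  \]
  In particular, for $g=0$, the energy solutions with compact support in $Q$
  are dense in $L^2(Q)$.
 \item[(b)] Let $\delta=\lambda=0$ and $g=0$. For every ball $B\subset\Omega$
  and every continuous $e:[0,T]\to[0,\infty)$ there is an energy solution
  $u\in\calX$, supported in $[0,T]\times B$, with
  \[
    \calE(t)=e(t)\qquad\text{for all }t\in[0,T].
  \]
  If $e\not\equiv0$, there are uncountably many such solutions with the same
  initial data.
 \item[(c)] Let $\delta=\lambda=0$ and $g=0$. For each pair of initial data in a
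  dense subset of the energy space there are uncountably many energy solutions
  with $\calE(t)<\calE(0)$ for all $t\in(0,T]$.
 \end{itemize}
\end{teor}

\section{Proof of Theorem~\ref{teo:main}}
\label{sec:proofs}

All assertions below are meant for sufficiently large $p$. The letters $C,c$
denote positive absolute constants, and $\Pi$ denotes a power $p^C$. They may
change from line to line. A quantity is called {\sl negligible}\/ if it is bounded
by $(9/10)^p$ times a fixed power of $p$. The first three steps construct the
building block.

\begin{prop}\label{prop:block}
 There is an absolute constant $C_*$ and, for each large $p$, a number
 $R\in[1,p^{C_*}]$ with the following property. For every $b$ with $|b|\le1/50$
 there are $q\in[p^{-C_*},1]$ and a function $V\in C^3(\RR\times\RR^3)$,
 $1$-periodic in time, such that
 \begin{gather}
   V=q\Gamma\quad\text{for }|x|\ge1,\qquad\quad
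   \|V\|_{C^3}+\sup|b+V|^p\le p^{C_*},\label{block1}\\
   \int_0^1\!\!\int_{|x|<2}\big|\Box V+R^2\beta(b+V)\big|\dd x\dd t\le\frac qp .
   \label{block2}
 \end{gather}
\end{prop}

\noindent
The construction involves the parameters
\begin{equation}\label{param}
  \epsi=p^{-C_1},\qquad G=\epsi^{-2},\qquad
  \Lambda=\lceil p^{C_2}\rceil,\qquad L=p^{C_3}.
\end{equation}
The large absolute constants $C_1,C_2,C_3$ are chosen in this order. In Steps 1--3
the constants in $C$, $c$, $\Pi$ and $O(\cdot)$ do not depend on $C_1,C_2,C_3$,
although the required size of $p$ may. In particular, $\Pi\epsi$ can be made smaller
than any given power of $1/p$, and $\epsi^{1/p}\to1$ as $p\to\infty$. We write
$x=(x_1,x')$ and $s=|x'|$.

\medskip\noindent
\textbf{Step 1. A guided wave.}~~Set
\[
  K=p^7,\quad n=\lceil K^7\rceil,\quad \ell=j_n,\quad
  \kappa_1=\kappa_2=1,\quad \kappa_3=j_{5n-1}/j_n .
\]
By \eqref{mcmahon}, $\kappa_3^2=25+O(n^{-2})$. Let $k^1=(1,0)$, $k^2=(0,1)$,
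$k^3=(1,1)$, and let
\[
  M(k)=k_1^2+k_2^2+(\kappa_3^2-2)k_1k_2
\]
be the quadratic form with $M(k^i)=\kappa_i^2$. These three values are radial
eigenvalues of the disc $\{s<\ell\}$. No other low harmonic is resonant:

\begin{lemm}\label{lem:nonres}
 If $k\in\ZZ^2$, $0<|k|\le K$ and $k\notin\{\pm k^1,\pm k^2,\pm k^3\}$, then
 $|\ell^2M(k)-j_l^2|\ge cK^{-10}$ for every $l\ge1$.
\end{lemm}
\begin{proof}
 Put $H(k)=k_1^2-k_1k_2+k_2^2$. Our assumption on $k$ gives $H(k)\ge2$.
 Since $4(5n-1)-1=5(4n-1)$, formula \eqref{mcmahon} yields
 \[
   \ell^2M(k)=\frac{\pi^2}{16}(4n-1)^2(k_1^2+23k_1k_2+k_2^2)
    +\frac{H(k)}4+O(K^{-12}).
 \]
 The integer $k_1^2+23k_1k_2+k_2^2$ is not zero, because $525$ is not a square.
 Hence $|\ell^2M(k)|\ge cn^2$, and we need only consider $l\ge cn$. For such $l$
 there is an integer $I$ with
 \[
   16\big(\ell^2M(k)-j_l^2\big)=\pi^2I+4(H(k)-1)+O(K^{-12}).
 \]
 The conclusion follows from \eqref{irrat}.
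\end{proof}

For $\vt\in(\RR/2\pi\ZZ)^2$ define
\[
  \Phi(\vt,s)=\sum_{i=1}^3J_0(\kappa_is)\cos(k^i\cdot\vt).
\]
We claim that
\begin{equation}\label{asym}
  -5/2\le\Phi\le3=\Phi(0,0),\qquad\quad |\Phi|\le3/2\quad\text{for }s\ge2 .
\end{equation}
Only the first inequality needs a proof. If one of the Bessel factors is negative,
its modulus is below $1/2$, so $|\Phi|\le5/2$. If $J_0(s)$ and $J_0(\kappa_3s)$ both
lie in $[0,1]$, then $\Phi\ge-2$. Indeed it suffices to check the corners of
$[0,1]^2$, and
$3+2\sum_i\cos(k^i\cdot\vt)=|1+e^{i\vt_1}+e^{-i\vt_2}|^2\ge0$.

Fix $|b|\le1/50$ and put
\[
  W_0=-\tfrac13(b+\epsi^{1/p})\,\Phi,\qquad f=\epsi^{-1}\beta(b+W_0).
\]
By \eqref{asym},
\begin{equation}\label{range}
  -\epsi^{1/p}\le b+W_0\le0.87,\qquad\quad |b+W_0|\le0.53\quad\text{for }s\ge2 .
\end{equation}
Thus the derivatives of $f$ of order $i\le4$ in $(\vt,x')$ are $O(p^i)$. The
positive part of $f$ is negligible, and so is $f$ itself for $s\ge2$. For
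$|\vt|,s\le p^{-1/2}$ we have $3-\Phi\le C/p$, and hence $f\le-c$.

Multiply $f$ by a fixed radial cutoff, equal to $1$ for $s\le2$ and to $0$ for
$s\ge3$. Let $f_k(s)$ be the Fourier coefficients in $\vt$ of the product. They are
real, $f_{-k}=f_k$, and $|f_k|\le Cp^3|k|^{-3}$ for $k\neq0$. It follows that
\begin{equation}\label{mean}
  -\int f_0\dd x'\ge cp^{-2},\qquad
  \sup_\vt\int_{s<\ell}\Big|f-\sum_{|k|\le K}f_ke^{ik\cdot\vt}\Big|\dd x'
  \le Cp^{-4}.
\end{equation}

The Fourier coefficient of $W_0$ at $\pm k^i$ is the eigenfunction
$\varphi_i=-\frac16(b+\epsi^{1/p})J_0(\kappa_is)$. Let $c_i\varphi_i$ be the
orthogonal projection of $f_{k^i}$ on $\varphi_i$ in $L^2(\{s<\ell\})$, so that
$|c_i|\le\Pi$. For $0<|k|\le K$ we solve, among radial functions vanishing at $s=\ell$,
\[
  (-\Delta_{x'}-M(k))\psi_k=
  \begin{cases}-f_k+c_i\varphi_i&\text{if }k=\pm k^i,\\
   -f_k&\text{otherwise,}\end{cases}
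\]
taking $\psi_k\perp\varphi_i$ in the first case. Lemma~\ref{lem:nonres} and the
simplicity of the eigenvalues bound $\psi_k$ in $L^2$ by $\Pi$. Elliptic regularity,
after rescaling to the unit disc, gives $\|\psi_k\|_{C^3}\le\Pi$. We set
\[
  W=W_0+\epsi\sum_{0<|k|\le K}\psi_ke^{ik\cdot\vt}.
\]
This function is real, vanishes at $s=\ell$, and has zero mean in $\vt$.

We now make $\vt$ a function of $(t,x_1)$. Let $M_i=\kappa_i^2+\epsi c_i$, and let
$\varsigma$ be the larger root of $\varsigma M_1+M_2/\varsigma=M_3-M_1-M_2$. Put
\[
  \Lambda_1=\Lambda,\quad \Lambda_2=\lfloor\varsigma\Lambda\rfloor,\qquad
  \vt_i=\Lambda_it-(\Lambda_i^2-M_i)^{1/2}x_1\quad(i=1,2).
\]
Then $W$ is $2\pi$-periodic in $t$. Expanding the square roots, we find
\begin{equation}\label{symbol}
  (\de_t^2-\de_{x_1}^2)e^{ik\cdot\vt}=-M'(k)e^{ik\cdot\vt},
\end{equation}
where $M'$ is a quadratic form with $M'(k^i)=M_i+O(1/\Lambda)$ for $i=1,2,3$.
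We take $\Lambda\ge\epsi^{-2}$. Then $M'(k)-M(k)=O(\Pi\epsi)$ for $|k|\le K$, and
\begin{equation}\label{boxW}
  \Box W=-\epsi\sum_{0<|k|\le K}f_ke^{ik\cdot\vt}+O(\Pi\epsi^2)
  \qquad\text{for }s\le\ell .
\end{equation}
Finally, $\Lambda_2/\Lambda_1$ differs by $O(n^{-2}+\Pi\epsi)\le K^{-3}$ from the
quadratic irrational $(23+\sqrt{525})/2$. Hence all time frequencies of $W$ are large:
\begin{equation}\label{freq}
  |k_1\Lambda_1+k_2\Lambda_2|\ge c\Lambda/K\qquad\text{for }0<|k|\le K .
\end{equation}

\medskip\noindent
\textbf{Step 2. The wall of the guide.}~~We first replace the Dirichlet condition
by a large constant potential. Consider the $C^{1,1}$ function equal to $y$ for
$y\ge1$ and to $e^{y-1}$ for $y\le1$. Let $\zeta$ be its convolution with an even
mollifier supported in $[-1/G,1/G]$. Then $\zeta(y)=y$ for $y\ge2$, and
$0<\zeta,\zeta'\le Ce^y$. Moreover $\zeta''-\one_{\{y<1\}}\zeta$ is bounded by $C$
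and vanishes for $|y-1|>1/G$. For all $s\ge0$ set
\[
  \widetilde W(t,x_1,s)=W(t,x_1,s^*),\qquad s^*=\ell-G^{-1}\zeta\big(G(\ell-s)\big).
\]
Thus $\widetilde W=W$ for $s\le\ell_*:=\ell-2/G$. For $s>\ell_*$, put
$E=e^{G(\ell-s)}$. The chain rule, \eqref{symbol} and the vanishing of $W$ at
$s=\ell$ give
\[
  \Box\widetilde W=G\zeta''\,\de_sW(s^*)+O(\Pi E),\qquad
  \widetilde W=-G^{-1}\zeta\,\de_sW(s^*)+O(\Pi E/G^2).
\]
Therefore, uniformly in $(t,x_1)$,
\begin{equation}\label{layer}
  |\widetilde W|\le\frac{\Pi E}G\quad(s>\ell_*),\qquad
  \int_{s>\ell_*}\big|\Box\widetilde W+G^2\one_{\{s>\ell-1/G\}}\widetilde W\big|\dd x'
  \le\frac\Pi G .
\end{equation}
We multiply $\widetilde W$ by a cutoff equal to $1$ for $s\le\ell+1/2$ and to $0$ for
$s\ge\ell+1$, and keep the same name. Since $E\le e^{-G/2}$ where the function is
changed, \eqref{layer} remains true.

Next we produce this potential by bursts. For $m\in[G^2,G^3]$ let
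\[
  Y''+\beta(Y)=0,\qquad Y(0)=0,\quad Y'(0)=m .
\]
The amplitude $A$ of $Y$ satisfies $A^{p+1}=(p+1)m^2/2$. Hence $1\le A\le2$,
$|Y'|\le m$, and
\begin{equation}\label{betabd}
  |\beta|+|\beta'|+|\beta''|\le\Pi m^2\qquad\text{on }[-A-1/p,A+1/p].
\end{equation}
From $|Y'|\ge m(1-|Y|/A)^{1/2}$ we see that the period $T_Y$ is at most $8A/m$.
Over one period,
\[
  \int\beta'(Y)\ge\frac p{A^2}\int|Y|^{p+1}=\frac p{A^2}\int|Y'|^2\ge\frac{16p}{T_Y},
\]
so the mean of $\beta'(Y)$ is at least $cpm^2$.

Take cutoffs $\chi_0\in C_c^\infty(0,1)$ and $\chi_1\in C_c^\infty(\ell-1/G,\ell+1)$
with values in $[0,1]$, depending continuously on $m$. We require them to equal $1$
at distance greater than $1/m$ from the endpoints, and to have $i$-th derivatives
$O(m^i)$. Let $\tau=2\pi\lceil G^4\rceil$. The integral $\int_0^1\chi_0\beta'(Y)\dd t$
lies between $cpm^2$ and $\Pi m^2$. By continuity we can fix $m\in[G^2,G^3]$ so that
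it equals $G^2\tau$. From now on $\chi_0$ and $Y|_{[0,\tau)}$ are extended
$\tau$-periodically. The function $Y$ will only be used on the support of $\chi_0$.
Then
\[
  \phi(t):=\chi_0(t)\beta'(Y(t))
\]
has mean $G^2$. Let $\phi_1$ be the periodic primitive of $\phi-G^2$ with $\phi_1(0)=0$.

Let $\de_t^{-1}$ denote division of each mode by $i(k_1\Lambda_1+k_2\Lambda_2)$. Define
\[
  X=\chi_1(s)\,\de_t^{-1}\widetilde W,\qquad Z=-\tfrac12\phi_1X,\qquad
  w=\widetilde W+Z .
\]
We have
\[
  \Box Z+(\phi-G^2)\chi_1\widetilde W=-\tfrac12\phi'X-\tfrac12\phi_1\Box X .
\]
By \eqref{symbol} and \eqref{freq}, the functions $\Lambda X$ and $\Lambda\Box X$ are
bounded by a power of $p$ whose exponent depends only on $C_1$. The same holds for
$\phi$, $\phi'$ and $\phi_1$. So we can choose $C_2$ in such a way that
\[
  |Z|+\big|\Box Z+(\phi-G^2)\chi_1\widetilde W+\phi\chi_1Z\big|\le G^{-2}.
\]
Replacing the indicator function in \eqref{layer} by $\chi_1$ changes the integral by
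at most $\Pi G/m\le\Pi/G$. We conclude that $w=W$ for $s\le\ell_*$, that $w=0$ for
$s\ge\ell+1$, that $|w|\le1/p$ for $s>\ell_*$, and that
\begin{equation}\label{wall}
  \int_{s>\ell_*}|\Box w+\phi\chi_1w|\dd x'\le\frac\Pi G,\qquad
  \int_{s>\ell_*}|w|^2\dd x'\le\frac\Pi{G^3},
\end{equation}
uniformly in $(t,x_1)$.

\medskip\noindent
\textbf{Step 3. Proof of Proposition~\ref{prop:block}.}~~Let
$\chi_2\in C_c^\infty(0,L)$ take values in $[0,1]$, equal $1$ on $[1,L-1]$, and have
derivatives bounded independently of $L$. The mean of the nonlinearity is balanced by
the static field
\[
  S_0=\Gamma*\big(-\epsi\chi_2(x_1)f_0(s)\big),\qquad
  q_0=-\epsi\int\chi_2f_0\dd x .
\]
By \eqref{mean} and $\log L\le p$,
\begin{equation}\label{charge}
  c\epsi p^{-2}L\le q_0\le C\epsi L,\qquad
  \|S_0\|_{C^3}\le\Pi\epsi\log L\le\Pi\epsi .
\end{equation}
Let $R$ be the least multiple of $\tau$ exceeding $L^2$. It does not depend on $b$.
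For $|x|\ge R/2$ we have $|D^i(S_0-q_0\Gamma)|\le C\epsi L^2|x|^{-2-i}$, $i\le3$.
Cutting off this difference, we obtain $S$ with $S=S_0$ for $|x|\le R/2$,
$S=q_0\Gamma$ for $|x|\ge R$, and
\begin{equation}\label{far}
  \|S\|_{C^3}\le\Pi\epsi,\qquad
  \|\Delta(S-S_0)\|_{L^1(\RR^3)}\le C\epsi L^2/R\le C\epsi .
\end{equation}
Define
\[
  U=b+S+\chi_0(t)\chi_1(s)\chi_2(x_1)\,(Y-b-S),\qquad V_0=U-b+\chi_2w .
\]
The function $V_0$ is $\tau$-periodic and equals $q_0\Gamma$ for $|x|\ge R$. It
satisfies $|b+V_0|\le A+1/p$. Its $C^3$ norm is bounded by a power of $p$ whose
exponent depends only on $C_1,C_2$. We estimate $F_0=\Box V_0+\beta(b+V_0)$ in four
regions.

\smallskip\noindent
{\sl The interior of the guide: $1\le x_1\le L-1$, $s\le\ell_*$.} Here $V_0=S+W$, so
$|V_0-W_0|\le\Pi\epsi\le1/p$. By \eqref{range}, $|\beta'|\le Cp\epsi$ between $b+W_0$
and $b+V_0$. Thus $\beta(b+V_0)=\epsi f+O(\Pi\epsi^2)$. Since $\Box S=-\epsi f_0$,
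relations \eqref{boxW} and \eqref{mean} give
\[
  \int_{s\le\ell_*}|F_0|\dd x'\le C\epsi p^{-4}+\Pi\epsi^2 .
\]

\noindent
{\sl The wall: $1\le x_1\le L-1$, $\ell_*<s<\ell+1$.} Here $\Box S=0$, and we write
\[
  F_0=\big[\Box w+\phi\chi_1w\big]+\big[\Box U+\beta(U)\big]
   +\big[\beta(U+w)-\beta(U)-\phi\chi_1w\big].
\]
The first bracket is controlled by \eqref{wall}. Outside the support of
$\chi_0\chi_1$, the other two are negligible. Where $\chi_0\chi_1=1$ we have $U=Y$, so
the second bracket vanishes and the third is at most $\Pi m^2w^2$ by \eqref{betabd}.
This happens for a time at most $1$ in each period. The remaining set of points
$(t,x')$ has measure at most $\Pi/m$ per period, and there both brackets are
$O(\Pi m^2)$. As $m\le G^3$ and $\tau\ge G^4$, we get
\[
  \frac1\tau\int_0^\tau\!\!\int_{\ell_*<s<\ell+1}|F_0|\dd x'\dd t
  \le\frac\Pi G+\frac{\Pi m^2}{\tau G^3}+\frac{\Pi m}\tau\le\Pi\epsi^2 .
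\]

\noindent
{\sl The ends: $x_1\in(0,1)\cup(L-1,L)$, $s<\ell+1$.} The integral of $|F_0|$ over this
set is bounded by a power of $p$ whose exponent depends only on $C_1,C_2$. We choose
$C_3$ so that it is at most $\epsi^2L$, and so that $\epsi L\ge\ell+1$.

\smallskip\noindent
{\sl The rest of the ball $\{|x|<2R\}$.} Here $V_0=S$. The integral of $|\beta(b+S)|$ is
negligible, and that of $|\Box S|$ is at most $C\epsi\le C\epsi^2L$ by \eqref{far}.

\smallskip
Summing up, taking $C_1$ large and recalling \eqref{charge}, we obtain
\[
  \frac1\tau\int_0^\tau\!\!\int_{|x|<2R}|F_0|\dd x\dd t
  \le(Cp^{-4}+\Pi\epsi)\,\epsi L\le\frac{q_0}p .
\]
The proposition follows with $V(t,x)=V_0(Rt,Rx)$ and $q=q_0/R$.\qed

\medskip\noindent
\textbf{Step 4. Reduction of the residual.}~~From now on only the statement of
Proposition~\ref{prop:block} is used, and $\Pi$ may depend on $C_*$. Put
\[
  P=2^{\lceil p\rceil},\qquad \gamma=1-30\alpha,\qquad
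  \nu=3-\sigma-(2+\alpha)\gamma=\alpha+(2+\alpha)(1-\gamma).
\]
Since $\alpha$, $1-\gamma$ and $\nu$ are $O(1/p)$, we have
\begin{equation}\label{exps}
  P^\alpha\ge4,\qquad P^\nu\le C,\qquad \Pi^{1-\gamma}\le2,\qquad R^\alpha\le4/3 .
\end{equation}

By a {\sl cube}\/ we mean a closed dyadic cube in the coordinates
$(t-x_1,x_1,x_2,x_3)$. The shear ensures that no face lies in a hyperplane of constant
time, and this will make our estimates uniform in time. The projection on $\RR^3$ of a
cube is an ordinary dyadic cube with the same side. A cube is {\sl present}\/ at time
$t$ if it meets $\{t\}\times\RR^3$. At most three cubes with the same projection are
present at any one time.

The {\sl residual}\/ of $u\in C^3$ is the $C^1$ function
\[
  F=\Box u+\delta u_t+\beta(u)-\lambda u-g .
\]
We give each cube $\calQ$, of side $\rho=\rho_\calQ$, a {\sl label}\/
$\theta=\theta_\calQ\le1/P$ which is a power of $2$. We call $\calQ$ {\sl admissible}\/
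for $u$ if $\rho$, $\rho\delta$ and $\rho^2\lambda$ are at most $1$ and, on $\calQ$,
\begin{equation}\label{admiss}
  \rho^\alpha|u|\le1,\qquad \rho^{1+\alpha}|Du|\le1,\qquad
  \rho^{2+\alpha}\big(|F|+\rho|DF|\big)\le\theta .
\end{equation}

\begin{lemm}\label{lem:step}
 Let $\calQ$ be admissible for $u$, with side $\rho$ and label $\theta$. There are a
 function $w\in C^3$, supported in the interior of $\calQ$, and a subdivision of
 $\calQ$ into finitely many labelled cubes $\calQ'$, admissible for $u+w$, such that
 for every $t$
 \begin{gather}
   \sum_{\calQ'\text{ present at }t}\theta_{\calQ'}^\gamma\rho_{\calQ'}^\sigma
    \le\frac12\,\theta^\gamma\rho^\sigma,\label{contr}\\
   \int\big(\rho^{-2}|w|^2+|Dw|^2+|w|^{p+1}\big)(t,x)\dd x
    \le C_p\,\theta^\gamma\rho^\sigma,\label{cost}
 \end{gather}
 where $C_p$ depends only on $p$.
\end{lemm}
\begin{proof}
 The statement is invariant under $u\mapsto\rho^\alpha u(z_0+\rho\,\cdot)$,
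 $F\mapsto\rho^{2+\alpha}F(z_0+\rho\,\cdot)$, which replaces $\delta,\lambda$ by
 $\rho\delta,\rho^2\lambda$. So we may assume $\rho=1$ and $\delta,\lambda\le1$. Set
 \[
   r=\theta^{30},\qquad \rho'=r/P .
 \]
 We divide $\calQ$ into cubes $\calS$ of side $\theta$, and these into cubes $\calQ'$
 of side $\rho'$. Note that $\theta\le2^{-p}$ is smaller than any fixed power of $1/p$.

 \smallskip\noindent
 {\sl Definition of $w$.} Let $z_\calS$ be the centre of $\calS$ and $\mu=F(z_\calS)$.
 On $\calS$,
 \begin{equation}\label{frozen}
   |F-\mu|\le C\theta^2,\qquad |u-u(z_\calS)|\le C\theta .
 \end{equation}
 If $|\mu|<\theta^2$ we set $w=0$ on $\calS$. Otherwise we may suppose
 $\theta^2\le\mu\le\theta$, because $\beta$ is odd. Let
 \[
   a=(R/r)^\alpha,\qquad b=u(z_\calS)/a .
 \]
 Then $a^p=aR^2r^{-2}$ and $|b|\le4^{-30}$. Take $V$ and $q$ from
 Proposition~\ref{prop:block}, and define $h$ by
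 \begin{equation}\label{defh}
   \mu h^3=aqr .
 \end{equation}
 The bounds on $q$ and $\mu$ give $\theta^{10}\le h\le\theta^9$.

 Let $\calG$ be the $\ZZ^3$-periodic function of mean zero with
 $-\Delta\calG=\sum_{k\in\ZZ^3}\delta_k-1$, where $\delta_k$ is the Dirac mass at $k$.
 Define
 \[
   \psi(t,x)=\mu h^2\calG\Big(\frac xh\Big)
    +a\sum_{k\in\ZZ^3}(V-q\Gamma)\Big(\frac tr+\frac{k_1}P,\frac{x-hk}r\Big).
 \]
 The terms of the sum have disjoint supports. By \eqref{defh} the singularities
 cancel, so $\psi\in C^3$. In the {\sl cell}\/ $hk+[-h/2,h/2]^3$ we write
 $t_k=t/r+k_1/P$ and $y=(x-hk)/r$. There
 \begin{equation}\label{psi}
   \psi=aV(t_k,y)+\mu h^2(\calG-\Gamma)\Big(\frac xh-k\Big),\qquad
   \Box\psi=-\mu+ar^{-2}(\Box V)(t_k,y).
 \end{equation}
 Put $d(x)=r+\operatorname{dist}(x,h\ZZ^3)=r(1+|y|)$ and $\omega=ar/d^2$. Since
 $\calG-\Gamma$ is smooth on $[-1/2,1/2]^3$, we get from \eqref{block1} and
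 \eqref{defh}
 \begin{equation}\label{psibd}
   |D^i\psi|\le\Pi\,ar\,d^{-1-i}\quad(i\le3),\qquad\quad
   h^{-3}\int_{\rm cell}\omega\dd x\le\Pi\theta h .
 \end{equation}
 Let $\chi$ be a cutoff with values in $[0,1]$, supported in the interior of $\calS$,
 equal to $1$ at distance greater than $\theta^2$ from $\de\calS$, and with
 $|D^i\chi|\le C\theta^{-2i}$. We set $w=\chi\psi$ on $\calS$.

 As $d\le\theta^2$, we have $|w|\le\Pi ar/d$ and $|w|+|Dw|\le\Pi\omega$. Hence each
 cell contributes at most $C_pa^2r\le C_pa\theta h^3$ to the integral in \eqref{cost}.
 At most $C(\theta/h)^3$ cells meet the projection of $\calS$, and at most
 $3\theta^{-3}$ cubes $\calS$ are present at time $t$. Since
 $a\theta\le2\theta^\gamma$, this proves \eqref{cost}.

 \smallskip\noindent
 {\sl The new residual.} Let $F'$ be the residual of $u+w$, and put
 \[
   M(\calQ')=\theta^2+\sup_{\calQ'}\big(|F'|+\rho'|DF'|\big).
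 \]
 If $w=0$ on $\calS$, then $M(\calQ')\le C\theta^2$ for $\calQ'\subset\calS$. In the
 other cubes $\calS$, by \eqref{psi}, $F'=F_1+F_2+F_3$ with
 \begin{gather*}
   F_1=F-\chi\mu,\qquad F_2=\Box(\chi\psi)-\chi\Box\psi+\delta w_t-\lambda w,\\
   F_3=\chi ar^{-2}(\Box V)(t_k,y)+\beta(u+w)-\beta(u).
 \end{gather*}
 Fix $t$. Let $\Sigma$ be the set of $x$ in the projection of $\calS$ for which $(t,x)$
 is within $2\theta^2$ of $\de\calS$. Thanks to the shear, $\Sigma$ lies in six slabs of
 width $C\theta^2$. So it has measure at most $C\theta^4$ and meets at most
 $C\theta(\theta/h)^3$ cells.

 Let $\calQ'\subset\calS$ be present at time $t$, and let $x$ be any point of its
 projection. Then $\calQ'$ lies within $C\rho'$ of $(t,x)$, and $d$ is comparable to
 $d(x)$ on $\calQ'$. If $x\notin\Sigma$, then $\chi=1$ on $\calQ'$. By \eqref{frozen}
 and \eqref{psibd}, on $\calQ'$ we have
 \[
   |F_1|+\rho'|DF_1|\le C\theta^2+\theta\one_\Sigma(x),\qquad
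   |F_2|+r|DF_2|\le\Pi\theta^{-4}\omega(x).
 \]

 We estimate $F_3$ first for $|y|\le3$. There $(u+w)/a=b+\chi V+O(\theta)$, and
 $|b+\chi V|\le\max(1,|b+V|)$. Since $p\theta\le1$, \eqref{block1} shows that $\beta$
 and $\beta'$ are bounded by $\Pi$ between $b+\chi V$ and $(u+w)/a$. Also
 $r|D(u+w)|\le\Pi a$. Therefore $|F_3|+r|DF_3|\le\Pi ar^{-2}$ and, where $\chi=1$,
 \[
   F_3=ar^{-2}\big(E_0(t_k,y)+O(\Pi\theta)\big),\qquad E_0:=\Box V+R^2\beta(b+V).
 \]
 The function $E_0$ has Lipschitz constant at most $\Pi$.

 For $|y|\ge1$ we have $\Box V=0$, and both $|u|$ and $|u+w|$ are at most
 $X:=2+a/(10|y|)$. Moreover
 \[
   X^{p-1}\le4^p+\Big(\frac a{5|y|}\Big)^{p-1}
   \le\theta^{-2}+\Pi P^{-1}r^{-2}|y|^{-3}.
 \]
 By the mean value theorem,
 \[
   |F_3|+r|DF_3|\le\Pi X^{p-1}\big(|w|+r|Dw|\big)
   \le\Pi\theta^{-2}\omega+\Pi P^{-1}ar^{-2}|y|^{-4}.
 \]
 We use the first estimate on $\calQ'$ if $|y|\le2$ at the point $x$, and the second
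 one otherwise. Evaluating $t_k$, $y$, $\omega$ and $\one_\Sigma$ at $(t,x)$, we
 arrive at
 \begin{align}\nonumber
   M(\calQ')\le{}&\Big[C\theta^2+\theta\one_\Sigma+\Pi\theta^{-4}\omega\Big]\\
   \label{major}
   &+ar^{-2}\Big[|E_0(t_k,y)|\one_{\{|y|\le2\}}
     +\Pi\,\frac{P^{-1}+\one_\Sigma}{(1+|y|)^4}\Big].
 \end{align}

 We label $\calQ'$ with the least power of $2$ that is not smaller than
 $(\rho')^{2+\alpha}M(\calQ')$. Since $M(\calQ')\le\Pi r^{-2-\alpha}$, the label is at
 most $\Pi P^{-2}\le1/P$. Furthermore $|u+w|\le3a$ and $|D(u+w)|\le\Pi a/r$. By
 \eqref{exps}, $\calQ'$ is admissible for $u+w$.

 \smallskip\noindent
 {\sl Summation.} The sum of $(\rho')^3M(\calQ')^\gamma$ over the cubes
 $\calQ'\subset\calS$ present at $t$ is at most three times the integral, over the
 projection of $\calS$, of the $\gamma$-th power of the right hand side of
 \eqref{major}. As $\gamma<1$, we may treat the terms separately.

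 By \eqref{psibd} the first bracket has mean at most $C\theta^2$. By H\"older's
 inequality it contributes at most $C\theta^3\theta^{2\gamma}$.

 For the second bracket, cover the projection of $\calS$ by a cubic block of at most
 $C(\theta/h)^3$ cells, where the number of cells along an edge is a multiple of $P$.
 The shifts $k_1/P$ are then equally distributed among the multiples of $1/P$ modulo
 $1$. By \eqref{block2}, the average over the block of
 $\int_{|y|\le2}|E_0(t_k,y)|\dd y$ is at most $q/p+\Pi/P\le2q/p$. Since
 $4\gamma\ge7/2$, the $y$-integral of the $\gamma$-th power of the second bracket has
 average at most
 \[
   C(q/p)^\gamma+\Pi(P^{-\gamma}+\theta)\le Cq/p .
 \]
 Here we used $q\ge p^{-C_*}$ and \eqref{exps}. In view of \eqref{defh}, the second
 line of \eqref{major} contributes at most
 \[
   C\Big(\frac\theta h\Big)^3r^3(ar^{-2})^\gamma\,\frac qp
   =C\theta^3(ar^{-2})^{\gamma-1}\frac\mu p
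   \le C\theta^3\,r^{\nu-\alpha}\,\frac\theta p .
 \]
 We finally sum over the cubes $\calS$ present at $t$. The left hand side of
 \eqref{contr} is at most
 \begin{align*}
   2(\rho')^{-\nu}\sum(\rho')^3M(\calQ')^\gamma
   &\le CP^\nu r^{-\nu}\big(\theta^{2\gamma}+p^{-1}\theta\,r^{\nu-\alpha}\big)\\
   &\le C\big(\theta^{\gamma-30\nu}+p^{-1}\big)\theta^\gamma .
 \end{align*}
 For large $p$ this is at most $\theta^\gamma/2$.
\end{proof}

\noindent
We fix $p_0$ so that all of the above holds, and $\sigma>0$, $\nu<1$, for $p\ge p_0$.

\medskip\noindent
\textbf{Step 5. Passage to the limit.}~~We prove (a). Constants may now depend on $p$
and on the data, but not on $\rho_0$ or $j$. The residual of $u_0:=v$ is $C^1$ and has
compact support in $Q$. For a small dyadic $\rho_0$, let $\calF_0$ be the family of
cubes of side $\rho_0$ that meet this support. These cubes lie in $Q$, and they are
admissible with a common label $\theta\le C\rho_0^{2+\alpha}$.

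Given $u_j$ and $\calF_j$, apply Lemma~\ref{lem:step} in each cube of $\calF_j$. Let
$u_{j+1}-u_j$ be the sum of the resulting corrections, which have disjoint supports,
and let $\calF_{j+1}$ be the family of all the new cubes. By \eqref{contr},
\[
  m_j:=\sup_t\sum_{\substack{\calQ\in\calF_j\\ \text{present at }t}}
   \theta_\calQ^\gamma\rho_\calQ^\sigma\le2^{-j}m_0,\qquad
  m_0\le C\rho_0^{-3+(2+\alpha)\gamma+\sigma}=C\rho_0^{-\nu}.
\]
By \eqref{cost}, the series $\sum_j(u_{j+1}-u_j)$ converges in $\calX$. Thus
$u_j\to u$ in $\calX$, the difference $u-v$ is supported in the union of $\calF_0$, and
\[
  \max_t\|u(t)-v(t)\|\le C\sum_j\rho_0\,m_j^{1/2}\le C\rho_0^{1-\nu/2}.
\]
This is less than $\eta$ for small $\rho_0$. The residual of $u_j$ vanishes outside the
cubes of $\calF_j$. By \eqref{admiss}, its $L^1(\Omega)$ norm at time $t$ is at most
\[
  \sum_{\substack{\calQ\in\calF_j\\ \text{present at }t}}
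   \theta_\calQ\,\rho_\calQ^{1-\alpha}\le m_j\longrightarrow0 .
\]
Since $\beta(u_j)\to\beta(u)$ in $C([0,T];L^{(p+1)/p}(\Omega))$, the limit $u$ solves
\eqref{eqn}. For $g=0$, every $v\in C_c^\infty(Q)$ is allowed, which gives the density
statement. This proves (a).

\medskip\noindent
\textbf{Step 6. Prescribing the energy.}~~Let $\delta=\lambda=0$ and $g=0$. By (a)
there is a nonzero solution $u_*$ with compact support in $(0,1)\times\{|x|<1\}$. We
extend it by zero. Its energy $e_*$ is continuous, and $I:=\int e_*>0$. A {\sl copy}\/
of $u_*$ is a solution of the form
\[
  \rho^{-\alpha}u_*\Big(\frac{t-t_i}\rho,\frac{x-x_i}\rho\Big),
  \qquad\text{with energy}\quad \rho^\sigma e_*\Big(\frac{t-t_i}\rho\Big).
\]
A finite sum of copies with disjoint supports is a solution, and the energies add.

Let $0\le e\in C_c(\RR)$, let $\eta>0$, and let $B'$ be a ball. We claim that some such
sum, supported in $\RR\times B'$, has energy $\tilde e$ with
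\begin{equation}\label{greedy}
  0\le e-\tilde e\le\eta .
\end{equation}
Put $e_1=(e-\eta/2)^+$. For $i=1,2,\dots$ let $t_i$ be the first time at which
$\int_{-\infty}^te_1=iI\rho^{1+\sigma}$, as long as there is one. Any interval $J$
contains $I^{-1}\rho^{-1-\sigma}\int_Je_1+O(1)$ of these points. Approximating $e_*$ by
step functions and using $\sigma>0$, we find that
\[
  \tilde e(t):=\sum_i\rho^\sigma e_*\Big(\frac{t-t_i}\rho\Big)\longrightarrow e_1(t)
  \qquad\text{uniformly as }\rho\to0 .
\]
Moreover $\tilde e$ vanishes outside the $\rho$-neighbourhood of the support of $e_1$.
On that neighbourhood $e-e_1\ge\eta/4$ if $\rho$ is small. Hence \eqref{greedy} holds
for small $\rho$. The number of copies is $O(\rho^{-1-\sigma})=o(\rho^{-3})$, so the
centres $x_i$ can be chosen to make their supports disjoint and contained in
$\RR\times B'$. The claim is proved.

To prove (b), extend $e$ to a nonnegative function in $C_c(\RR)$. Take disjoint balls
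$B_0,B_1,\dots$ in a compact subset of $B$. For $j=1,2,\dots$ apply the claim in $B_j$,
with $\eta=2^{-j}\eta_0$, to the part of $e$ not yet accounted for. The solutions
added after the $j$-th one have total energy at most $2^{-j}\eta_0$ at every time.
So their sum converges in $\calX$ to a solution with energy $e$. If $e\not\equiv0$ on
$[0,T]$, and $\eta_0$ and $\rho$ are small, one of the copies used for $j=1$ has its
time support in $(0,T)$ and fits in $B_0$. Moving this copy to any position in $B_0$
changes neither the initial data nor the energy. This proves (b).

For (c), take initial data in $C_c^\infty(\Omega)^2$; such data are dense in the energy
space. Let $z$ be a solution obtained from Lipschitz approximations of $\beta$, as in
\cite{Sa}. It satisfies $\calE(t)\le\calE(0)$. The approximations propagate with speed
at most one, so $z$ vanishes on $[0,t_0]\times B$ for some $t_0\in(0,T)$ and some ball
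$B\subset\Omega$. Let $u$ range over the solutions with common initial data given by
(b) in $B$, with $e(t)=\eta(t_0-t)^+$. They vanish for $t\ge t_0$. Hence $z+u$ is an
energy solution, and its energy is the sum of those of $z$ and $u$. This energy is
strictly smaller than its initial value at all positive times. As $\eta\to0$, the
initial data of $z+u$ tend to those of $z$. This proves (c) and completes the proof of
Theorem~\ref{teo:main}.\qed

\begin{osse}\label{rem:ineq}
 Take $e$ strictly decreasing in (b), with $e(T)=0$. The resulting solutions satisfy
 \eqref{enineq} for all $s<t$, which is more than the criterion used in \cite{BRSS}
 requires. Yet they lose all their energy, with neither damping nor forcing. Taking $e$
 constant shows that even the energy equality does not restore uniqueness. There is no
 conflict with weak-strong uniqueness \cite{St,MM}: the data in (b) are rough, and the
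 nonzero solutions that start from rest violate \eqref{enineq} when $\lambda=0$.
\end{osse}

\begin{osse}\label{rem:damp}
 Let $\delta>0$, $\lambda=0$ and $g=0$. By (a), a solution starting from rest can have
 arbitrarily large norm at any prescribed positive time. So the class of all energy
 solutions has no bounded absorbing set, and a restriction such as the one in \cite{Ze}
 cannot be dispensed with. Under strong damping, by contrast, energy solutions are
 unique for every $p$ \cite{KZ}.
\end{osse}

\begin{osse}\label{rem:sign}
 The wall of the guide uses both signs of $\beta$, and in three dimensions some use of
 both signs is unavoidable. Suppose that $u$ has compact support and
 $\Box u+(u^+)^p=0$. The forward fundamental solution is a positive measure, so
 $u\le0$. Then $\Box u=0$, and $u=0$.
\end{osse}

\begin{osse}\label{rem:open}
 The size of $p$ matters because each stage raises the amplitude by a power of the
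 scale ratio, with exponent of order $1/p$. This loss must be outweighed by the gain in
 \eqref{block2}. We do not know whether Theorem~\ref{teo:main} holds for every $p>5$.
 The growth of the amplitude is also what makes the background $b$ small in
 Lemma~\ref{lem:step}. For this reason the proof does not cover the constraint
 $|u|\le1$ itself.
\end{osse}

\end{document}
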